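# Choosing roots of polynomials as eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite $k$, a smooth family of real-rooted polynomials in any number of parameters divides the characteristic polynomial of a $C^k$-family of symmetric matrices. More generally, every hyperbolic principal symbol with smooth coefficients divides the determinant of a symmetric hyperbolic system with $C^k$-coefficients.

In [13] Kriegl, Losik and Michor proved that a smooth curve of real-rooted polynomials has twice differentiable roots. In several parameters the ordered roots are locally Lipschitz, by Bronshtein's theorem [6]. Eigenvalues of symmetric matrices behave in the same way, for much simpler reasons; see the survey [20]. We shall see that this is no coincidence. Up to a finite loss of derivatives, the roots of every such family *are* eigenvalues of symmetric matrices. Nothing is assumed about multiplicities, flatness, or the number of parameters.

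The closest earlier results are algebraic. Ternary hyperbolic forms, and real-rooted polynomials depending polynomially on one parameter, are symmetric determinants [11], [10]. If a cofactor is allowed, the same holds over Dedekind domains [2]. It also holds in any dimension when the roots are simple, by theorems of Kummer [14], [15]; see also [16]. For differentiable coefficients, the polynomial $\tau^2-f$ can be treated by writing $f$ as a sum of squares. This gives $C^k$-matrices in one parameter [4] and $C^{1,1}$-matrices in general [9].

That method cannot go further, since there is a smooth $f\ge0$ in four variables which is not a finite sum of squares of $C^2$-functions [5]. The same example shows that the cofactor in our theorem is indispensable, even if we pass to a power of the polynomial: $(\tau^2-f)^j=\det(\tau-A)$ implies $2jf=\operatorname{tr}A^2$. Our proof does not give explicit values for the numbers $r$ and $N$ below, and it leaves the case $k=\infty$ open. We do not control the roots of the cofactor, so we claim nothing about the generalized Lax conjecture.

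By a *form* we mean a polynomial
$$P(\xi,\tau)=\tau^n-a_1(\xi)\tau^{n-1}+\dots+(-1)^na_n(\xi),$$
where $a_j$ is real and homogeneous of degree $j$ in $\xi\in\mathbb R^l$. We identify $P$ with the vector in $\mathbb R^q$ of all coefficients of the $a_j$. The form is *hyperbolic* if its roots $\tau$ are real for all real $\xi$. The hyperbolic forms make up a closed semialgebraic set $S\subset\mathbb R^q$.

A *pencil* of size $\nu$ is a sum $T(\xi)=\sum\xi_iT_i$ with real symmetric $\nu\times\nu$-matrices $T_i$. Let $\operatorname{rem}(T,P)$ be the remainder of $\det(\tau-T(\xi))$ on division by $P$. It is homogeneous of degree $\nu$ in $(\xi,\tau)$ and depends polynomially on $T$ and $P$. We say that $T$ *represents* $P$ if $\operatorname{rem}(T,P)=0$. Then every direct sum $T\oplus T'$ represents $P$ too.

**Theorem.** *Given $l,m,n,k\ge1$, there are integers $r$ and $N$ with the following property. For every $C^r$-mapping $P:M\to S$ on a paracompact smooth manifold of dimension $m$ there are $C^k$-mappings $A_1,\dots,A_l$ from $M$ to the real symmetric $N\times N$-matrices such that*
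$$P(x)(\xi,\tau)\quad\text{divides}\quad\det\bigl(\tau-\xi_1A_1(x)-\dots-\xi_lA_l(x)\bigr)\qquad\text{for all }x\in M.$$
*Moreover:*

1. *Let $U$ be an irreducible nonsingular real algebraic subset of a sphere, and let $y\in\mathbb R[U]$. Let $P$ be a form and $T$ a pencil of size $\nu$, both with coefficients in $\mathbb R[U]$. Suppose that $P$ is hyperbolic at each point of $U$ and that $y^{\nu(\nu+1)}$ divides $\operatorname{rem}(T,P)$. Then $P$ is represented by a pencil $\Lambda(T)+yG$, where $\Lambda$ is a constant linear mapping between spaces of symmetric matrices and $G$ is a pencil over $\mathbb R[U]$.*

2. *There are $r,N,C$, depending only on $l,m,n,k$, such that every smooth $P:(-1,2)^m\to S$ whose derivatives of order $\le r$ are bounded by $1$ is represented on $[0,1)^m$ by a family of pencils of size $N$ and of norm at most $C$ in $W^{k,\infty}(\mathbb R^m)$.*

For $l=1$ and $\xi=1$ this is the announced statement on polynomials in one variable. It transfers the regularity theory of symmetric matrices to roots. For instance, if $A$ is $C^2$, then the sum of its $j$ largest eigenvalues is locally semiconvex. So each continuous root of a $C^r$-family is locally a difference of convex functions, being a continuous selection from finitely many such functions [23].

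Part (1) says that an approximate representation of an algebraic family can be made exact by a small correction. For (2) we consider all scales on which $P$ has an approximate representation. Modulo functions which are flat on all these scales, $P$ turns out to be induced from a polynomial family. Then (1) gives either an exact representation or a still finer scale.

**Proof.** We start with a device of de Bruijn [7]. For a form $P$ and $t\ge0$ put
$$P^{[t]}(\xi,\tau)=\tfrac12\bigl(P(\xi,\tau+i\mu)+P(\xi,\tau-i\mu)\bigr),\qquad \mu=\sqrt t\,|\xi|.$$
This is a form which depends polynomially on $P$ and $t$, and $P^{[0]}=P$.

*If all roots of $P(\xi,\cdot)$ satisfy $|\operatorname{Im}\tau|\le\sqrt t\,|\xi|$, then $P^{[t]}\in S$.* Indeed, let $\operatorname{Im}\tau>0$ and $\mu>0$. For each root $\lambda$ we have $|\tau+i\mu-\lambda|\ge|\tau-i\mu-\bar\lambda|$, strictly if $\operatorname{Im}\lambda\le0$. So the two summands have different absolute values.

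Moreover, for $P$ in a bounded set, its roots satisfy
$$|\operatorname{Im}\tau|\le C\operatorname{dist}(P,S)^{1/n}|\xi|,\tag{$*$}$$
because $|\operatorname{Im}\tau|^n\le|P_0(\xi,\tau)|$ for all $P_0\in S$.

Let us deduce the main assertion from (2), applied with $k+1$. In a chart we may assume that $P$ is defined near $[-1,2]^m$. Replacing $a_j$ by $c^ja_j$ for a small $c>0$, we may assume that its derivatives of order $\le r$ are bounded by $1/2$. Mollify $P$ and apply the device above with a small constant $t$. This approximates $P$ in $C^r$ by smooth mappings into $S$. The pencils given by (2) have a subsequence converging in $C^k$, and the limit represents $P$ on $(0,1)^m$.

The resulting open cover of $M$ has a locally finite refinement consisting of $m+1$ families of pairwise disjoint open sets. Shrink this refinement and multiply the local pencils by cut-off functions. Each family then yields one pencil on $M$, and the direct sum of these $m+1$ pencils represents $P$ everywhere.

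&nbsp;

*Proof of* (1). We may assume that $y\neq0$ and that the sphere is centered at $0$. The ring $\mathbb R[U]\otimes\mathbb C[\xi]$ is a domain. Let $F_0$ be its field of fractions and $F$ an algebraic closure.

A *model* is a nonsingular complex projective variety $X$ whose function field is a finite extension of $F_0$ in $F$. Any two models are dominated by a third. A *point* $p$ is a compatible family of points $p_X\in X$. The union $W$ of the local rings at the $p_X$ is a valuation ring of $F$ with residue field $\mathbb C$. It is Henselian, since $F$ is algebraically closed. We write $v$ for its valuation, $\mathfrak m$ for its maximal ideal, and $f(p)$ for the residue of $f\in W$.

Let $\mathcal E$ be the ring of all *real valued* functions $g/h$, where $g$ and $h$ are real polynomials in the real and imaginary parts of finitely many elements of $W$, and $h(p)\ne0$. Identities between elements of $\mathcal E$ and of $F$ are understood on a dense open subset of some model.

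(1a) *Claim. Let $\lambda,v_1,\dots,v_c\in F$, and suppose that $\lambda\in\sum\mathcal Ev_i$ at every point $p$. Then $\det(\lambda-\sum v_iB_i)=0$ for some real symmetric matrices $B_i$.*

Hermitian forms and polarization are used in a similar way in [16].

For a model $X$, let $O_X$ be the set of points at which $\lambda=\sum c_iv_i$ holds with real valued coefficients that are regular there, as rational functions of the real and imaginary parts of affine coordinates. This set is open, and its preimage in a dominating model $X'$ lies in $O_{X'}$. By assumption the compact sets $X\setminus O_X$ have empty inverse limit. So $O_X=X$ for some $X\subset\mathbb{CP}^e$.

Clearing denominators at a given point, we get an identity
$$H\lambda=\sum H_iv_i\quad\text{on }X.$$
Here $H$ and the $H_i$ are real valued polynomials in $(z,\bar z)$ of a common bidegree $(d,d)$, and $H\ne0$ at that point. Multiply the identity by $H$ and by a power of $|z|^2$, and add finitely many such identities. So we may assume that $H>0$ on $X$, and that $X$ is defined by homogeneous polynomials $g_j$ of degree $d$. Adding a large multiple of $\sum|g_j|^2$, we get $H>0$ on $\mathbb{CP}^e$.

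By Quillen's theorem [22], [8], the coefficient matrix of $|z|^{2j}H$ is then positive definite for large $j$. Hence we may assume that $H=|f(z)|^2$ and $H_i=\langle B_if(z),f(z)\rangle$, with a vector $f$ of homogeneous polynomials and Hermitian matrices $B_i$. Compress the $B_i$ to the span of the values of $f$ on $X$. Locally on $X$, the function
$$\bigl\langle\bigl(\lambda(z)-\textstyle\sum v_i(z)B_i\bigr)f(z),f(w)\bigr\rangle$$
is holomorphic in $z$, antiholomorphic in $w$, and zero for $z=w$. So it vanishes identically, and $(\lambda-\sum v_iB_i)f=0$. Finally replace each $B_i$ by its underlying real matrix. This is symmetric, and a fixed matrix conjugates it to $B_i\oplus\bar B_i$. The claim follows.

Now we fix a point $p$. Call a real linear subspace $\mathcal V\subset F$ *saturated* if $F\cap\mathcal E\mathcal V=\mathcal V$. In the next five claims $\mathcal V$ is saturated. Then so is $e\mathcal V$ for every $e\in F\setminus0$. For $Y\in\mathcal V\setminus0$ put $W_Y=W\cap Y^{-1}\mathcal V$.

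(1b) *Claim. The eigenvalues of a symmetric matrix with entries in $\mathcal V$ lie in $\mathcal V$. Each $W_Y$ is an $\mathbb R$-algebra. If $f(p)\notin\mathbb R$ for some $f\in W_Y$, then $W_Y=W$. If $u_1,\dots,u_j\in W_Y\cap\mathfrak m$ and $\varphi$ is a real Nash germ at $0\in\mathbb R^j$, then $\varphi(u)\in W_Y$.*

Here $\varphi(u)\in W$ is defined because the Nash germs form the Henselization of the polynomial ring at $0$. That the $W_Y$ are rings is the analogue of the defining property of Arf rings [18].

If $Tf=\mu f$, we may assume that the entries of $f$ lie in $W$ and that one of them is $1$. Then
$$\mu=\sum T_{ij}\operatorname{Re}(f_j\bar f_i)/|f|^2\in\mathcal E\mathcal V.$$
Next, an element $f\in W$ lies in $W_Y$ as soon as $\operatorname{Im}f=\sum c_i\operatorname{Im}u_i$ with $c_i\in\mathcal E$ and $u_i\in W_Y$, for then $f-\sum c_iu_i\in\mathcal E$. This criterion applies to products. It applies to all $f\in W$ if some $\operatorname{Im}u_i$ is invertible in $\mathcal E$.

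Finally, a Nash germ is a component of the solution $f(u)$ of a real polynomial system $G(u,f)=0$ with $\partial G/\partial f$ invertible at the base point. The equation $\operatorname{Im}G(u,f)=0$ can be written as $a\operatorname{Im}u+b\operatorname{Im}f=0$, where $a,b$ are matrices over $\mathcal E$ and $b(p)$ is this invertible Jacobian. So the criterion applies again.

A *chart* is a subring $R=\mathbb R\langle u_1,\dots,u_j\rangle\subset W$, consisting of all real Nash germs in elements $u_i\in\mathfrak m$ that are algebraically independent over $\mathbb C$. It is a regular Henselian local ring, and any regular system of parameters can serve as coordinates. An inclusion of charts is given by substitution of real Nash germs. By (1b), $YR\subset\mathcal V$ holds as soon as $Y$ and all $Yu_i$ lie in $\mathcal V$.

(1c) *Claim. Let $R$ be a chart with $YR\subset\mathcal V$, where $Y\neq0$. Let finitely many $f_i\in R$, not all zero, and weights $d_i\ge1$ be given. Then there is $\sigma\in W\setminus0$ with all $f_i/\sigma^{d_i}\in W$, such that one of the following holds:*

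- *$Y\sigma W\subset\mathcal V$;*
- *there is a chart $R'\supset R$, algebraic over $R$, which contains $\sigma$ and all $f_i/\sigma^{d_i}$, such that $Y\sigma R'\subset\mathcal V$ and some $f_i/\sigma^{d_i}$ has order $<d_i$ in $R'$.*

The $f_i$ are regular on a smooth real variety with a real point whose Henselized local ring is $R$. Put $d=\prod d_i$ and $I=(f_i^{d/d_i})$. We use Hironaka's order reduction for the marked ideal $(I,d)$, see [12], 3.69. It gives a finite sequence of blowings-up with smooth centers, such that the current ideal has order $\ge d$ along each center. At each step the ideal is pulled back and divided by the $d$-th power of the exceptional divisor. At the end its order is everywhere $<d$.

We follow the center of the valuation $v$, starting with $\sigma=1$ and $R'=R$. Suppose that the next center of blowing-up passes through the current point. Write it as $u_1=\dots=u_c=0$, with $v(u_1)$ minimal among $v(u_1),\dots,v(u_c)$. Then $f_i/\sigma^{d_i}\in(u_1,\dots,u_c)^{d_i}$. Replace $\sigma$ by $\sigma u_1$. For this new $\sigma$, the ring $W_{Y\sigma}$ contains $R'$ and the quotients $u_2/u_1,\dots,u_c/u_1$.

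If one of these quotients has a non-real residue, the first alternative holds by (1b). Otherwise we subtract the residues and use the results in place of $u_2,\dots,u_c$ as coordinates of the next chart. At the end we reach the second alternative.

Call $\lambda\in W$ *hyperbolic over* $R$ if it is a root of a monic polynomial over $R$ which, as a germ on $\mathbb R^j$, has only real roots. The next step is the splitting and multiplicity argument of [1], [13], combined with blowings-up as in [17].

(1d) *Claim. If $YR\subset\mathcal V$ and $\lambda$ is hyperbolic over $R$, then $Y\lambda\in\mathcal V$.*

We use induction on the degree of the polynomial. Subtracting the mean of its roots, we may assume that $a_1=0$. If all $a_j$ vanish, then $\lambda=0$. Otherwise apply (1c) to the $a_j$ with weights $j$. Then $\lambda/\sigma$ is a root of the monic polynomial $P^1$ with coefficients $b_j=a_j/\sigma^j$. So $\lambda/\sigma\in W$, which settles the first alternative.

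In the second alternative, $P^1$ has real roots where $\sigma\ne0$, and hence everywhere by continuity. Thus $b_2\le0$ and $|b_j|\le C|b_2|^{j/2}$. If $b_2(0)=0$, then $b_2$ has order $\ge2$ and each $b_j$ has order $\ge j$, which is excluded. So $P^1(0)$ has two distinct roots, and $P^1$ splits over $R'$ by Hensel's lemma. The induction hypothesis, applied to $R'$, $Y\sigma$ and $\lambda/\sigma$, gives the claim.

(1e) *Claim. Let $y\in R\setminus0$ with $yR\subset\mathcal V$, and let $t_1,\dots,t_c\in R\cap\mathcal V\cap y^2W$. Then either $y^2W\subset\mathcal V$, or there is a chart $R'\supset R$, algebraic over $R$, with $y^2R'\subset\mathcal V$ and all $t_i\in y^2R'$.*

We use induction on $\dim R$. Apply (1c), with $Y=y$, to $y$ with weight $1$ and the $t_i$ with weight $2$. In the first alternative $y^2W\subset y\sigma W\subset\mathcal V$. In the second, replace
$$(R,\ \mathcal V,\ y,\ t_i)\qquad\text{by}\qquad(R',\ \sigma^{-2}\mathcal V,\ y/\sigma,\ t_i/\sigma^2).$$
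The hypotheses are preserved, and the conclusion for the new data implies the conclusion for the old. If $y$ is now a unit, we are done. Otherwise $v(y)>0$, and one of the $t_i$, call it $w$, has order exactly $1$.

Write $R=\mathbb R\langle w,u\rangle$ and $R_0=\mathbb R\langle u\rangle$. The ring $W_y$ contains $R$ and $w/y$, so $wR\subset\mathcal V$. Let $y_0,t_{i0}\in R_0$ be congruent to $y,t_i$ modulo $wR$. Since $v(w)\ge2v(y)$, we have $v(y_0)=v(y)$. Thus $R_0,y_0,t_{i0}$ satisfy the hypotheses. By induction we may assume that there is a chart $R_0'=\mathbb R\langle u'\rangle$, algebraic over $R_0$, with $y_0^2R_0'\subset\mathcal V$ and $t_{i0}\in y_0^2R_0'$.

The element $w/y_0^2$ lies in $W_{y_0^2}$. If its residue $\gamma$ is not real, then $y^2W\subset\mathcal V$. Otherwise put $R'=\mathbb R\langle u',w/y_0^2-\gamma\rangle$. This chart contains $w$, and hence $R$. In it, $y/y_0$ is a unit and $y_0^2$ divides all $t_i$. Since $y_0^2R'\subset\mathcal V$, the claim is proved.

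(1f) *Claim. Let $y\in R\setminus0$ with $yR\subset\mathcal V$, and let $T$ be a symmetric $\nu\times\nu$-matrix with entries in $R\cap\mathcal V$. If $\lambda$ is hyperbolic over $R$ and $\det(\lambda-T)/y^{\nu(\nu+1)}$ is integral over $R$, then $\lambda\in\mathcal V$.*

We use induction on $\nu$. Subtracting $\operatorname{tr}T/\nu$ from $T$ and $\lambda$, we may assume that $\operatorname{tr}T=0$. Some eigenvalue $\mu$ of $T$ satisfies $\lambda-\mu\in y^{\nu+1}W$. By (1b) we may therefore assume that $y^{\nu+1}W\not\subset\mathcal V$.

Suppose that, in a chart $R'\supset R$, an element $e$ divides $y^2$ and all entries of $T$. Then
$$\det(\lambda/e-T/e)\big/y^{\nu(\nu-1)}\quad\text{is integral over }R'.\tag{$**$}$$
So $\lambda/e$ is integral over the normal ring $R'$, and its minimal polynomial has coefficients in $R'$. This polynomial has real roots where $e\neq0$, because $\lambda$ is hyperbolic. Thus $\lambda/e$ is hyperbolic over $R'$.

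If all entries of $T$ lie in $y^2W$, then (1e) allows us to take $e=y^2$ with $eR'\subset\mathcal V$. So $\lambda\in\mathcal V$ by (1d). This covers $\nu=1$.

Otherwise $\nu\ge2$ and $v(y)>0$. Apply (1c), with $Y=y$, to $y^2$ and the entries of $T$, all with weight $1$. The first alternative would give $y^3W\subset\mathcal V$, which we have excluded. So there are a chart $R'$ and an entry $e$ of $T$ which divides $y^2$ and all other entries in $R'$, and $yeR'\subset\mathcal V$.

The matrix $T'=T/e$ has entries in $R'\cap W_e$. Its residue $T'(p)$ is traceless and nonzero, hence not scalar. By $(**)$ the residue of $\lambda'=\lambda/e$ is an eigenvalue of $T'(p)$. The spectral projection for this eigenvalue and orthonormalization give
$$\det(\tau-T')=\det(\tau-T_1)\det(\tau-T_2).$$
Here $T_1,T_2$ are symmetric of size $<\nu$, their entries are real Nash functions of those of $T'$, and $\lambda'(p)$ is not an eigenvalue of $T_2(p)$. By (1b) the entries of $T_1$ lie in $R'\cap e^{-1}\mathcal V$.

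The domain $R'[\lambda']$ is finite over a Henselian local ring, so it is local, and $\det(\lambda'-T_2)$ is a unit in it. By $(**)$ the induction hypothesis applies to $R'$, $e^{-1}\mathcal V$, $y$, $T_1$ and $\lambda'$. It gives $\lambda\in\mathcal V$.

(1g) We finish the proof of (1). Write $\operatorname{rem}(T,P)=y^{\nu(\nu+1)}K$. Let $x_i$ be the coordinates on $U$, and let $d\ge1$ bound the degrees in $x$ of $y$ and of the coefficients of $P$ and $K$. Put $D=(\nu^2+\nu+1)d$. Let $V\subset F$ be the real span of the entries of $T(\xi)$ and of all $y\xi_ix^\alpha$ with $|\alpha|\le D$.

It suffices to show that each root $\lambda\in F$ of $P$ lies in $\mathcal EV$ at each point $p$. For then, by (1a), $\lambda$ is an eigenvalue of a pencil $\Lambda(T)+yG$, and the direct sum over the $n$ roots represents $P$.

Fix $p$, and let $v(\xi_1)$ be minimal among the $v(\xi_i)$. Dividing by $\xi_1$, we may assume that $\xi_1=1$ and that all $\xi_i\in W$. The space $\mathcal V=F\cap\mathcal EV$ is saturated. Put $\gamma=\min(0,\min_i v(x_i))$. Then $v(\lambda)\ge d\gamma$, and $\det(\lambda-T)=y^{\nu(\nu+1)}K(\xi,\lambda)$ has valuation at least $\nu v(y)+D\gamma$. So some eigenvalue $\mu\in\mathcal V$ of $T$ satisfies
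$$v(\lambda-\mu)\ge v(y)+D\gamma.$$

If $\gamma<0$, say $\gamma=v(x_1)$, then $\sum(x_i/x_1)^2\in\mathfrak m$, since $U$ lies in a sphere. So some $x_i/x_1$ has a non-real residue. By (1b) we get $yx_1^DW\subset\mathcal V$, and hence $\lambda\in\mathcal V$. If $\gamma=0$ and some $x_i$ or $\xi_i$ has a non-real residue, then $yW\subset\mathcal V$, with the same conclusion.

In the remaining case $v$ is centered at a point of the nonsingular set $U\times\mathbb R^{l-1}$. The Henselized local ring there is a chart $R$, with coordinates among the $x_i-x_i(p)$ and $\xi_i-\xi_i(p)$. Hence $yR\subset\mathcal V$, and (1f) applies. This proves (1).

&nbsp;

*Proof of* (2). Suppose that (2) fails. Then for each $j$ there is a smooth $P_j:(-1,2)^m\to S$, with derivatives of order $\le j$ bounded by $1$, which is not represented on $[0,1)^m$ with size and norm $\le j$. Translate the domain of $P_j$ by $3je_1$, and regard all $P_j$ together as one mapping $P$. Let $\Omega$ be the union of the translated cubes $[0,1)^m$.

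A *global pencil* is a family of pencils of a fixed size and of class $W^{k,\infty}(\mathbb R^m)$. Call $E\subset\Omega$ *good* if it is bounded, or if some global pencil represents $P$ on $E$. By taking direct sums we see that $\Omega$ is not a finite union of good sets. So there is an ultrafilter $\mathcal U$ on $\Omega$ which contains no good set.

From now on "almost all" and limits refer to $\mathcal U$. Inequalities between functions of $x\in\Omega$ are meant for almost all $x$. We write $a\lesssim b$ if $|a|\le Cb$ for some constant $C$.

(2a) A *level* is a family of half-open dyadic cubes $Q\subset\Omega$ of side $\le1/2$, whose union belongs to $\mathcal U$ and whose concentric open triples $3Q$ are disjoint. We denote a level by the function $\delta$ which gives the side of the cube $Q$ containing $x$. We may always restrict to almost all of its cubes. Any two levels are comparable, and $\delta'\le\delta$ implies $2Q'\subset2Q$.

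Subdivide the cubes of a level $\delta$, and sort the subcubes into $3^m$ classes with disjoint triples. One of the classes is a level. In this way we get the levels $2^{-j}\delta$, and for each $\varepsilon>0$ a level between $\frac12\delta^{1+\varepsilon}$ and $\delta^{1+\varepsilon}$.

Call $\delta$ *attained* if there are a global pencil $T$, of size $\nu$ say, and a real number $a>k\nu(\nu+1)$, such that $T$ is a polynomial of bounded degree on the cubes $2Q$ and
$$\sup_{2Q}|\operatorname{rem}(T,P)|\lesssim\delta^a.$$
The level $1/2$ is attained, with $T=0$. If $\delta$ is attained, then so are the levels just constructed from it, for small $\varepsilon$, with the same $T$. By a *fine* level we mean any sufficiently small attained level.

A *function on the level* $\delta$ is a smooth function $f$ on the union of the open cubes $2Q$. It is *bounded* if $\delta^{|\alpha|}\sup_{2Q}|\partial^\alpha f|\lesssim1$ for each $\alpha$. It is *moderate* if $\delta^if$ is bounded for some $i$. Both properties pass to smaller levels, and $P$ is bounded on every level.

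On $2Q$ we use the coordinate $s\in(-1,1)^m$ obtained by translation and division by $\delta$. In this coordinate a bounded function has a limit in $C^\infty$, by the Arzelà–Ascoli theorem. The point $x$ itself has a limit $s_0\in[-\frac12,\frac12]^m$.

Let $\mathcal G$ be the direct limit, over all attained levels, of the rings of moderate functions modulo equality on almost all cubes. If $f$ is moderate on an attained level $\delta_0$, then all fine $\delta$ satisfy $\delta\le\delta_0^{1+\varepsilon}$ for a fixed $\varepsilon>0$. Hence there are $\theta>0$ and $i$ such that, on every fine level,
$$\delta^{|\alpha|}\sup_{2Q}|\partial^\alpha f|\lesssim\delta^{\theta|\alpha|-i}\qquad\text{for all }\alpha.\tag{$\dagger$}$$

Call $f\in\mathcal G$ *flat* if $|\partial^\alpha f(x)|\le\delta^j$ for each $\alpha$, each $j$ and each attained $\delta$. By Taylor's formula, a flat $f$ satisfies $\sup_{2Q}|f|\lesssim\delta^j$ for all $j$, on every attained level on which $(\dagger)$ holds. The flat functions form an ideal which is stable under differentiation. Let $\mathcal A$ be the quotient ring. We shall treat it as Rückert treated the ring of convergent power series.

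(2b) *Claim. Let $f\in\mathcal G$ be non-flat. On every fine level there is $\kappa>0$, constant on each cube, such that $\kappa$ and $1/\kappa$ are moderate, $f/\kappa$ is bounded, and the limit of $f/\kappa$ has finite order at $s_0$.*

There are $\beta$ and $j$ with $\delta^{|\beta|}|\partial^\beta f(x)|\ge\delta^j$ for all fine $\delta$. With $\theta,i$ from $(\dagger)$, choose $d>|\beta|$ with $\theta d-i>j$. Put
$$\kappa=\max_{|\alpha|<d}\delta^{|\alpha|}\sup_{2Q}|\partial^\alpha f|.$$
Then $\kappa\ge\delta^j$, and $f/\kappa$ is bounded. If $\delta$ tends to $0$, the limit of $f/\kappa$ is a nonzero polynomial of degree $<d$. Otherwise $\kappa\lesssim1$, and the derivative of order $\beta$ of the limit does not vanish at $s_0$. This proves the claim.

The order of the limit at $s_0$ is the least $|\alpha|$ such that $\delta^{|\beta|}\partial^\beta f(x)\lesssim\delta^{|\alpha|}|\partial^\alpha f(x)|$ for all $\beta$. It cannot increase when $\delta$ decreases, so it is constant for fine $\delta$. The lowest homogeneous part of the Taylor series of the limit at $s_0$ is then independent of $\delta$, up to a positive factor. We denote it by $\operatorname{in}(f)$. It depends only on the class of $f$ in $\mathcal A$. Since limits multiply, $\mathcal A$ is a domain and $\operatorname{in}(fg)=\operatorname{in}(f)\operatorname{in}(g)$.

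For any system of linear coordinates on $\mathbb R^m$, with basis $e_1,\dots,e_m$, let $\mathcal G_i\subset\mathcal G$ consist of the functions which depend, on each cube, only on the first $i$ coordinates. Let $\mathcal A_i$ be its image in $\mathcal A$.

(2c) *Claim. Each $\mathcal A_i$ is a regular Noetherian ring.*

By (2b), $\mathcal A_0$ is a field. For the induction we need Malgrange's theorem in the following form.

*Let $F_*$ be smooth near $s_0\in\mathbb R^i$, and let $F_*(s_0+te_i)$ have order $d$ at $t=0$. Then on a fixed neighborhood of $s_0$, all $F$ close to $F_*$ in $C^\infty$ and all smooth $H$ can be written as $F=uw$ and $H=qw+\rho$. Here $u$ does not vanish, $w$ is a monic polynomial of degree $d$ in $s_i$, and $\rho$ is a polynomial of degree $<d$ in $s_i$. The smooth functions $u,w,q,\rho$ depend continuously on $(F,H)$ in $C^\infty$.*

The continuity holds because division by the generic monic polynomial is given by continuous linear operators [19]. One obtains the coefficients of $w$ by setting the generic remainder of $F$ equal to zero and using the implicit function theorem.

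Let $f\in\mathcal G_i$ be non-flat, and let $d=\deg\operatorname{in}(f)$. After a linear change of the first $i$ coordinates we have $\operatorname{in}(f)(e_i)\ne0$. Apply the theorem to $f/\kappa$ on a fine level $\delta$. For large $j$, the fixed neighborhood contains almost all doubled cubes of the level $2^{-j}\delta$. So we get
$$f=uw\quad\text{in }\mathcal G_i,\tag{$\ddagger$}$$
where $u$ or $-u$ is the square of a unit, and $w\in\mathcal G_{i-1}[z]$ is monic of degree $d$. Here $z$ is the $i$-th coordinate, measured from the center of the respective unit cube of $\Omega$.

Differentiation shows that $\mathcal A_{i-1}[z]\subset\mathcal A_i$ is a polynomial ring. For each $j$, division by $w^j$ shows that
$$\mathcal A_{i-1}[z]/(w^j)\longrightarrow\mathcal A_i/(w^j)$$
is surjective. It is also injective. Indeed, suppose that $\rho=qw^j\neq0$ in $\mathcal A_i$, with $\rho$ of degree $<dj$ in $z$. Then $\operatorname{in}(\rho)$ has degree $<dj$ in the $i$-th variable, whereas $\operatorname{in}(q)\operatorname{in}(w)^j$ has degree $\ge dj$ in it.

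Every nonzero ideal of $\mathcal A_i$ contains such a $w$, for suitable coordinates. So $\mathcal A_i$ is Noetherian by induction. Its completion at a nonzero prime is the completion of $\mathcal A_{i-1}[z]$ at a prime. So $\mathcal A_i$ is regular, again by induction.

We shall use the finiteness theorem [3], 2.7.2: an open semialgebraic set is a finite union of sets $\{h_1>0,\dots,h_c>0\}$ with real polynomials $h_\mu$, and similarly for closed sets and weak inequalities.

(2d) *Claim. Suppose that the classes of $f_1,\dots,f_c\in\mathcal G_i$ are positive for some ordering of the fraction field of $\mathcal A_i$. Then, on every fine level, almost all cubes $2Q$ contain a point at which all $f_j$ are positive.*

For $i=0$ this holds because a positive non-flat constant is a square. Let $i>0$. Choose coordinates in which $(\ddagger)$ applies to all $f_j$, say $f_j=u_jw_j$, and let $\epsilon_j$ be the sign of $u_j$. Then all $\epsilon_jw_j$ are positive in the ordering.

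Let $a$ be the vector of all coefficients of the $w_j$. The condition that all $\epsilon_jw_j(z)$ are positive for some $z$ is open and semialgebraic in $a$. It is satisfied in the real closure of our ordered field. So there are real polynomials $h_\mu$ whose positivity implies the condition, and such that the elements $h_\mu(a)\in\mathcal G_{i-1}$ are positive in the ordering.

Let $\delta$ be fine. The induction hypothesis, applied to the levels $2^{-b}\delta$ with $b$ large, gives points $s'$ as close to $s_0$ as we wish at which all $h_\mu(a)$ are positive. Hence all $\epsilon_jw_j$ are positive at some point of the line $s'+\mathbb Re_i$.

The polynomial $w_j/\delta^{\deg w_j}$ is monic in $s_i$, and its limit has order $\deg w_j$ at $s_0$. So its roots on this line are close to $s_0$, for almost all cubes. Every sign pattern of the $w_j$ which occurs on the line therefore occurs close to $s_0$. There $f_j=u_jw_j$ holds, and the claim follows.

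(2e) *Claim. There are a polynomial mapping $\Phi:\mathbb R^e\to S$ and $g\in\mathcal G^e$ such that $P-\Phi(g)$ is flat.*

Write $\mathbb R^q\setminus S$ as a finite union of sets $\{h_1>0,\dots,h_c>0\}$, and consider one of them. Since $P$ has values in $S$, by (2d) no ordering of the fraction field of $\mathcal A$ makes all $h_\mu(P)$ positive. For a regular local ring, an ordering of the residue field lifts to an ordering of the fraction field in which each unit has the sign of its residue. So by (2c) no homomorphism from $\mathcal A$ to a real closed field makes all $h_\mu(P)$ positive. By the Positivstellensatz [3], 4.4.1, there is an identity
$$\prod_\mu h_\mu(P)^{2j}+\sum_{J\subset\{1,\dots,c\}}\sigma_J\prod_{\mu\in J}h_\mu(P)=0$$
with sums of squares $\sigma_J\in\mathcal A$.

By Popescu's theorem [21], a regular Noetherian $\mathbb R$-algebra is a filtered direct limit of smooth $\mathbb R$-algebras. So $P$ and these finitely many identities come from a smooth algebra $B=\mathbb R[X_1,\dots,X_e]/I$ under a homomorphism $B\to\mathcal A$. Let $g\in\mathcal G^e$ lift the image of $X$, and let $P_1\in\mathbb R[X]^q$ stand for the preimage of $P$. Let $f$ be a vector of generators of $I$, with real zero set $Z$. The identities show that $P_1(Z)\subset S$.

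Since $B$ is smooth, the projection $\mathbb R[X]/I^n\to B$ has a section. So there is a polynomial mapping $\pi\equiv\operatorname{id}$ modulo $I$ with $f\circ\pi\equiv0$ modulo $I^n$. Near each point of $Z$, again by smoothness,
$$\operatorname{dist}(\pi(X),Z)\le C|f(\pi(X))|\le C'|f(X)|^n.$$
By $(*)$ the roots of $P_1(\pi(X))$ satisfy $|\operatorname{Im}\tau|\le c(X)|f(X)||\xi|$, where the least such $c\ge0$ is locally bounded on $\mathbb R^e$. It is also semialgebraic, so $c^2\le h$ for a polynomial $h$. Then
$$\Phi=(P_1\circ\pi)^{[h|f|^2]}$$
is a polynomial mapping into $S$, and $\Phi\equiv P_1$ modulo $I$. This proves the claim.

(2f) *Claim. There are an attained level $\delta$ and a global pencil $\tilde T$, bounded on this level, which represents $\Phi(g)$ on almost all cubes $\frac32Q$.*

Choose an attained $\delta$ on which $(\dagger)$ holds for $g$ and for $P-\Phi(g)$. Let $T$, of size $\nu$, be as in the definition of attained levels. Put $y=\delta^k$ and $L=\nu(\nu+1)$.

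By $(\dagger)$, Taylor's formula gives, for every $b$,
$$g=g_0(s)+\delta^bh(s)\quad\text{on }2Q.$$
Here $h$ is bounded on the level $\delta$, and $g_0$ is a polynomial of bounded degree whose coefficients are $\lesssim\delta^{-i}$, with $i$ independent of $b$. Consider the polynomial mapping
$$\Pi(s,\eta)=\Phi\bigl(g_0(s)+\delta^b\eta\bigr)\in S,\qquad(s,\eta)\in\mathbb R^m\times\mathbb R^e.$$
For $b$ large we have $\Pi(s,\eta)-P(s)\lesssim y^L$, uniformly for $s\in(-1,1)^m$ and $|\eta|\le1$. All norms on polynomials of bounded degree are equivalent. Hence
$$\operatorname{rem}\bigl(T(s),\Pi(s,\eta)\bigr)=y^LK(s,\eta),$$
where the degrees and the coefficients of $T$, $\Pi$ and $K$ are bounded independently of $Q$. Let $\Sigma$ be the set of all tuples $(T,\Pi,K,y)$ with these bounds and with $0\le y\le1$, for which this identity holds and $\Pi$ has values in $S$. It is compact and semialgebraic.

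Such a set is a finite union of polynomial images of irreducible nonsingular real algebraic subsets of spheres. Indeed, by the finiteness theorem it is a union of projections of compact algebraic sets $\{h_\mu=t_\mu^2\}$. By resolution of singularities and induction on the dimension, these are finite unions of images of compact nonsingular algebraic sets under regular mappings. Passing to graphs makes the mappings polynomial. Finally, one adds a coordinate $t$ with $|z|^2+t^2$ equal to a large constant, and takes irreducible components.

So for one such set $U_0$, the tuple belonging to $Q$ is the image of a point $c_Q\in U_0$, for almost all $Q$. Choose a constant $c$ with $|s|^2+|h(s)|^2\le c-1$ on these cubes. Apply (1) to $\Pi$, $T$ and $y$ on
$$U=U_0\times\{(s,\eta,t):|s|^2+|\eta|^2+t^2=c\}.$$
This gives $\Lambda$ and $G$, which do not depend on $Q$. Let $\chi$ be a cut-off function with support in $(-1,1)^m$, equal to $1$ on $[-\frac34,\frac34]^m$. Put
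$$\tilde T=\Lambda(T)+\sum_Q\delta^k\,\chi(s)\,G\Bigl(c_Q,\ s,\ h(s),\ \sqrt{c-|s|^2-|h(s)|^2}\Bigr),$$
where the sum runs over almost all cubes. The summands have disjoint supports. Because of the factor $\delta^k$, their derivatives of order $\le k$ in the original coordinates are uniformly bounded. So $\tilde T$ is a global pencil, and it has the required properties.

(2g) We now reach a contradiction by a decomposition into cubes like that of Fefferman and Phong [9]. By (2e) and (2f), the vector valued function $f=\operatorname{rem}(\tilde T,P)$ is flat, and it is bounded on the level $\delta$. We have $f(x)\ne0$ for almost all $x$, since $\mathcal U$ contains no good set.

Let $\tilde\nu$ be the size of $\tilde T$, and put $a=k\tilde\nu(\tilde\nu+1)+1$. On the cubes $2Q$ define
$$\varrho=\max_{|\alpha|<2a}|\partial_s^\alpha f|^{1/(2a-|\alpha|)}.$$
By Taylor's formula, on almost all cubes,
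$$\varrho(s')\le C\max\bigl(\varrho(s),|s-s'|\bigr)\qquad\text{for all }s,s'.$$
Since $f$ is flat, we have $0<\varrho(x)\le\delta_1^2$ for every attained level $\delta_1$. In particular $\varrho(x)\le\delta$.

Assign to $x$ a dyadic cube $Q'\ni x$ whose side $\delta'$ lies between $\frac12\epsilon\delta\varrho(x)$ and $\epsilon\delta\varrho(x)$, where $\epsilon>0$ is a small constant. Then $3Q'\subset2Q$, and $\varrho$ is comparable to $\varrho(x)$ on $3Q'$. So two such cubes whose triples meet have comparable sides, and each triple meets only a bounded number of others. Hence the cubes $Q'$ fall into finitely many families with disjoint triples. One of these families contains the cube assigned to almost all $x$. It is a level $\delta'$, and
$$\varrho(x)^2\lesssim\delta'\le\delta^2,\qquad\sup_{3Q'}|f|\lesssim\varrho(x)^{2a}\lesssim\delta'^{\,a}.$$

On each $2Q'$ replace $\tilde T$ by its Taylor polynomial of degree $2a-1$, using a cut-off function supported in $3Q'$. The derivatives of order $j\le k$ of this change are
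$$\lesssim\delta^{-2a}\delta'^{\,2a-j}\le\delta'^{\,a-j}.$$
So we obtain a global pencil which is polynomial on the cubes $2Q'$, and whose remainder there is still $\lesssim\delta'^{\,a}$. Thus $\delta'$ is attained. But then $\delta'\le\varrho(x)\le\delta'^{\,2}$, which is impossible. This proves (2), and with it the theorem. $\square$
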